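\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{thmletter}{Theorem}
\renewcommand{\thethmletter}{\Alph{thmletter}}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Q}{\overline{\mathbb Q}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\Eb}{\overline{\mathbf E}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\X}{\boldsymbol X}
\newcommand{\hh}{\mathfrak h}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\wt}{\operatorname{wt}}

\title[Abelian varieties and values of $E$-functions]{Diophantine approximation on abelian varieties and values of $E$-functions}
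\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the approximation theorem of Siegel and Faltings for rational points of abelian varieties remains true for hypersurfaces whose coefficients are values of arbitrary $E$-functions, or are algebraic over such values. In particular, on an elliptic curve over a number field, only finitely many rational points $P$ satisfy $|x(P)-e|\leq H(x(P))^{-\varepsilon}$.
\end{abstract}

\maketitle

\section{Introduction}

Rational points on an abelian variety are scarce, and one therefore expects them to approximate a given target very poorly. Let $\Q\subset\C$ be the field of algebraic numbers and let $A\subset\PP^N$ be an abelian variety over a number field $\K\subset\Q$. For $x\in A(\K)$, given by homogeneous coordinates in $\K$, we write $\|x\|$ for the largest modulus of these coordinates and $H(x)$ for the absolute multiplicative height. For algebraic targets, the expectation was confirmed by Siegel \cite{Si} in dimension one and by Faltings \cite[Thm.\ 2]{Fa} in general.

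\begin{thmletter}\label{thm:A}
Let $G\in\Q[X_0,\ldots,X_N]$ be a form and let $\varepsilon>0$. There exists $C>0$ such that, for every $x\in A(\K)$,
\begin{equation}\label{eq:faltings}
\text{either}\quad G(x)=0\quad\text{or}\quad |G(x)|\geq C\|x\|^{\deg G}H(x)^{-\varepsilon}\,.
\end{equation}
\end{thmletter}

By the Mordell--Weil theorem and the Borel--Cantelli lemma, \eqref{eq:faltings} also holds for almost all forms with complex coefficients. The classical constants of analysis are believed to behave like almost all numbers in such questions (see \cite{La}), so \eqref{eq:faltings} should hold for them too. We consider here the ring $\E$ of values of $E$-functions at algebraic points, which contains $\Q$, the numbers $e^\alpha$ and the Bessel values $J_0(\alpha)$, $\alpha\in\Q$. The general lower bound available for this ring is the following Liouville-type inequality, due to Fischler and Rivoal \cite{FR1} and proved in another way by Adamczewski and Faverjon \cite[Thm.\ 1.3]{AF1}.

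\begin{thmletter}\label{thm:B}
Let $\xi_1,\ldots,\xi_r\in\E$. There exist $C_1,C_2>0$ such that, for every $(a_1,\ldots,a_r)\in\Z^r$, the sum $\sum a_j\xi_j$ is zero or has modulus at least $C_1(\max|a_j|)^{-C_2}$.
\end{thmletter}

For forms with coefficients in $\E$, this yields \eqref{eq:faltings} with a fixed large exponent in place of $\varepsilon$. Our aim is to obtain every $\varepsilon>0$. We begin with linear forms. If $\ell=(\ell_1,\ldots,\ell_r)$ is a tuple of linear forms over $\K$, then $H(\ell)$ denotes the height of the projective point whose coordinates are $1$ and all their coefficients.

\begin{thm}\label{thm:linear}
Assume that the embedding $A\subset\PP^N$ is symmetric and projectively normal. Let $\xi_1,\ldots,\xi_r\in\E$ and $\varepsilon>0$. There exist $C_1,C_2>0$ such that, for all linear forms $\ell_1,\ldots,\ell_r\in\K[X_0,\ldots,X_N]$ and every $x\in A(\K)$, the form $G=\sum\xi_j\ell_j$ satisfies
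$$
\text{either}\quad G(x)=0\quad\text{or}\quad|G(x)|\geq C_1\|x\|\,H(\ell)^{-C_2}H(x)^{-\varepsilon}\,.
$$
\end{thm}

\begin{rem}
Three features of this statement deserve mention.
\begin{itemize}
\item The $E$-functions may have coefficients in any number field, and no independence is required of them or of their values.
\item The usual proofs of Theorem~\ref{thm:A} place the same algebraic target in each factor of a product $A^m$. We replace it with a truncated $E$-function, using a separate variable in each factor. The main new ingredient is a zero estimate along the corresponding differential equations (Proposition~\ref{prop:zero}).
\item As in Theorem~\ref{thm:A}, the constants are not effective.
\end{itemize}
\end{rem}

The restrictions on the embedding and on the degree can be removed, and the field of coefficients can be enlarged. Let $\Eb$ be the algebraic closure in $\C$ of the fraction field of $\E$. For a polynomial $P$ over $\Z$, let $H(P)$ be the largest modulus of its coefficients.

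\begin{thm}\label{thm:main}
Let $A\subset\PP^N$ be any abelian variety over $\K$. Let $\xi\in\Eb^{\,r}$, $D\geq1$ and $\varepsilon>0$. There exist $C_1,C_2>0$ with the following property. For every $P\in\Z[U_1,\ldots,U_r,X_0,\ldots,X_N]$ of total degree at most $D$ and homogeneous in $X$, and for every $x\in A(\K)$,
$$
\text{either}\quad P(\xi,x)=0\quad\text{or}\quad|P(\xi,x)|\geq C_1\|x\|^{\deg_XP}H(P)^{-C_2}H(x)^{-\varepsilon}\,.
$$
In particular, Theorem~\ref{thm:A} holds for every form with coefficients in $\Eb$.
\end{thm}

This statement contains both Theorem~\ref{thm:A} and Theorem~\ref{thm:B}. Its simplest consequence is the following.

\begin{coro}\label{coro:elliptic}
Let $A$ be an elliptic curve over $\K$ with Weierstrass coordinates $(x,y)$. Let $\xi\in\Eb$ and $\varepsilon>0$. Then $|x(P)-\xi|>H(x(P))^{-\varepsilon}$ for all but finitely many $P\in A(\K)$.
\end{coro}

One may take, for instance, $\xi=e$, $e^{\sqrt2}$ or $\sqrt{e+J_0(1)}$. Even for $\xi=e$ and the curve $y^2=x^3-2$ over $\mathbb Q$, the best earlier exponent that we know of is $2+\varepsilon$.

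\subsection{Organization of the paper}
Section~\ref{sec:def} collects definitions and standard tools. Section~\ref{sec:E} contains what we need about $E$-functions, and Section~\ref{sec:zero} contains the zero estimate. Theorem~\ref{thm:linear} is proved in Section~\ref{sec:proof}, and the other two results are deduced in Section~\ref{sec:deduce}. Section~\ref{sec:history} discusses earlier work and the origin of the techniques.

\section{Main definitions}\label{sec:def}

\subsection{$E$-functions}
A series $\sum a_kz^k/k!\in\Q[[z]]$ is an $E$-function if it satisfies a non-zero linear differential equation over $\Q[z]$ and if, for some $C$ and all $k$, the conjugates of $a_k$ and a common denominator of $a_0,\ldots,a_k$ have modulus at most $C^{k+1}$. These functions are entire of exponential type and form a differential ring $\cE$. One has $\E=\{f(1):f\in\cE\}$. We use the following result of Andr\'e \cite[Thms.\ 4.2 and 4.3]{An}.

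\begin{thmletter}\label{thm:C}
Every $E$-function is annihilated by an operator in $\Q[z,d/dz]$ whose leading coefficient is a power of $z$ and which has a basis of solutions $(F_1,\ldots,F_\mu)z^\Lambda$, where $F_j\in\cE$ and $\Lambda$ is an upper triangular matrix with rational entries.
\end{thmletter}

\subsection{Heights}
For a place $v$ of a number field $\mathbb L$, let $|\cdot|_v$ extend the usual absolute value on $\mathbb Q$, and put $n_v=[\mathbb L_v:\mathbb Q_v]/[\mathbb L:\mathbb Q]$. For a point $x$, put $h(x)=\log H(x)$. For a Laurent polynomial $Q$ over $\mathbb L$, let $\|Q\|_v$ be the sum of the absolute values of its coefficients if $v$ is archimedean, and their maximum otherwise. This norm is submultiplicative. For a finite family $\mathcal F$, such as the entries of a matrix, put
$$
\|\mathcal F\|_v=\max\bigl(1,\max_{Q\in\mathcal F}\|Q\|_v\bigr),\qquad h(\mathcal F)=\sum_vn_v\log\|\mathcal F\|_v\,.
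$$
For an integer $\tau\geq2$, set
$$
\rho(\tau)=\prod_{p\leq\tau}p^{1/(p-1)}\,,
$$
the product being over primes. All conjugates of this algebraic integer have the same modulus, and $\log\rho(\tau)=\log\tau+O(1)$ by Mertens' formula. Variables named $z$ and $s$ will come with an integer $\tau$. We write $\|\cdot\|^*_v$ and $h^*$ for the norms and heights computed after the substitutions $z=\rho(\tau)u$ and $s=\rho(\tau)u'$. The same convention applies to several pairs $(z_i,s_i)$, each with its own $\tau_i$.

We use Siegel's lemma in the following form, a consequence of \cite[Thm.\ 8]{BV} and Hadamard's inequality. Suppose that a subspace of $\Q^n$ is defined over $\mathbb L$ and is cut out by linear forms over $\Q$ of height at most $\hh$. Then it has a basis in $\mathbb L^n$ whose logarithmic projective heights have sum at most $n(\hh+c_{\mathbb L})$, where $c_{\mathbb L}$ depends only on $\mathbb L$.

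\subsection{Abelian varieties}\label{sec:ab}
Let $\cL=\mathcal O(1)|_A$ be symmetric and projectively normal. By the theorem of the cube, $[2]^*\cL\simeq\cL^4$, and the map $(x,x')\mapsto(x-x',x+x')$ pulls $\cL\boxtimes\cL$ back to $\cL^2\boxtimes\cL^2$. Hence duplication is given everywhere on $A$ by a tuple $\boldsymbol\Delta$ of quartic forms. Moreover, there is a square matrix $\mathbf B$ of forms of bidegree $(2,2)$ which has rank one at every $(x,x')\in A^2$, whose non-zero columns represent $x-x'$, and whose non-zero rows represent $x+x'$.

The N\'eron--Tate height $\hat h=h+O(1)$ is the square of a Euclidean norm $|\cdot|$ on the finite-dimensional space $A(\K)\otimes\mathbb R$. See \cite{BG} for these facts.

\section{Preliminary results on $E$-functions}\label{sec:E}

Write $\xi_j=f_j(1)$ with $f_j\in\cE$, $1\leq j\leq r$. Take the direct sum of the companion systems of the operators given by Theorem~\ref{thm:C}. We obtain a column vector $g\in\cE^\nu$ with $g_j=f_j$ for $j\leq r$, and a matrix $M$ over $\Q[z,1/z]$ with $g'=Mg$. This system has a fundamental matrix $F(z)z^\Lambda$, where $F$ has entries in $\cE[1/z]$.

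The function $\det F$ has exponential type and no zero in $\C^\times$. It thus equals $cz^ke^{\gamma z}$, and its Laurent expansion shows that $c$ and $\gamma$ are algebraic. So $F^{-1}$ also has entries in $\cE[1/z]$.

Let $\mathsf Y(z)$ be the matrix solution of $\mathsf Y'=-\mathsf YM$ on $|z-1|<1$ with $\mathsf Y(1)=\mathrm I$. Then
\begin{equation}\label{eq:constant}
\mathsf Y(z)g(z)=g(1)\,.
\end{equation}
The flow of this dual system is $(z,Y)\mapsto(z+s,Y\Psi(z,s))$, where
\begin{equation}\label{eq:flow}
\Psi(z,s)=F(z)(1+s/z)^{-\Lambda}F(z+s)^{-1}=\sum_{k\geq0}M_k(z)s^k\,.
\end{equation}
We have $M_0=\mathrm I$ and $(k+1)M_{k+1}=M_k'-MM_k$. Thus $M_k$ is a Laurent polynomial with exponents $O(k)$. If $q$ is a denominator of the coefficients of $M$, then $q^kk!M_k$ has integral coefficients. We put $\Psi_\tau=\sum_{k<\tau}M_ks^k$.

\subsection{Heights of truncations}

The ordinary height of a truncation of order $\tau$ can be of size $\tau\log\tau$. Rescaling the variable removes the logarithm.

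\begin{lem}\label{lem:trunc}
Let $\sum c_kz^k\in\cE$ and let $k_0\geq0$ be an integer. For $\tau\geq2$, we have
$$
h^*\Bigl(\sum_{k<\tau}c_{k+k_0}z^k\Bigr)\ll\tau\qquad\text{and}\qquad h^*(\Psi_\tau)\ll\tau\,.
$$
\end{lem}

\begin{proof}
Put $\rho=\rho(\tau)$ and fix an integer $C\geq1$. The exponent of a prime $p$ in $k!$ is at most $k/(p-1)$. Hence the numbers $\rho^k/k!$, $k\leq C\tau$, have the common denominator $\prod_{\tau<p\leq C\tau}p^C=e^{O(\tau)}$. Their conjugates have modulus at most $e^\rho=e^{O(\tau)}$. Therefore the family $(c_k\rho^k)_{k\leq C\tau}$ has height $O(\tau)$, which gives the first estimate.

Write $F=\sum F_iz^i$ and $F^{-1}=\sum\widetilde F_jz^j$, the indices being bounded below. By \eqref{eq:flow},
$$
\rho^kM_k(\rho u)=\sum_{i,j}(\rho^iF_i)\binom{j-\Lambda}{k}(\rho^j\widetilde F_j)\,u^{i+j-k}\,.
$$
For $k<\tau$, the left-hand side has exponents $O(\tau)$, so only indices $i,j=O(\tau)$ matter. By the first part, the outer factors form a family of height $O(\tau)$. The middle factor is the coefficient of $T^k$ in $(1+T)^j(1+T)^{-\Lambda}$. The entries of $(1+T)^{-\Lambda}$ are linear combinations of the $G$-functions $(1+T)^a\log^l(1+T)$, $a\in\mathbb Q$. So the middle factors also form a family of height $O(\tau)$.
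\end{proof}

\subsection{A functional version of the target}

Let $V\subset\A^{1+\nu^2}$ be the Zariski closure of the graph of $\mathsf Y$, with coordinates $(z,Y)$. It is irreducible and defined over $\Q$. Its open subset $V^\times=V\cap\{z\neq0\}$ is invariant under the flow, since the derivative of a relation is a relation.

Choose entries $y=(y_1,\ldots,y_t)$ of $Y$, $t\geq0$, such that $(z,y)$ is a transcendence basis of $\Q(V)$. Let $\mathsf y(z)$ and $\mathsf y_\tau(s)$ be the corresponding entries of $\mathsf Y(z)$ and $\Psi_\tau(1,s)$. Let $L=(L_1,\ldots,L_r)$ be new variables.

\begin{lem}\label{lem:Gamma}
There exists $\Gamma\in\cE[y,L]$ with the following properties.
\begin{itemize}
\item[\rm(a)] $\Gamma(z,\mathsf y(z),L)$ is the product of $\sum\xi_jL_j$ and a polynomial in $L$ whose coefficients are holomorphic on $|z-1|<1$.
\item[\rm(b)] If $l\in\C^r$ and $\sum\xi_jl_j\neq0$, then $\Gamma(z,y,l)$ is not identically zero.
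\end{itemize}
\end{lem}

\begin{proof}
Choose $\theta\in\Q[V]$ which is integral over $\Q[z,y]$ and generates $\Q(V)$ over $\Q(z,y)$. Let $\phi\in\Q[z,y][T]$ be its monic minimal polynomial. Choose a non-zero $\delta\in\Q[z,y]$ such that the entries of $\delta Y$ lie in $\Q[z,y,\theta]$. Put $\mathcal G=\sum_{j\leq r}L_j\,(Yg(z))_j$. On $V$ we have $\delta\mathcal G=R(z,y,L,\theta)$ for some $R\in\cE[y,L,T]$. Let $\Gamma$ be the determinant of multiplication by $R$ on $\cE[y,L][T]/(\phi)$.

By the Cayley--Hamilton theorem, $\Gamma$ belongs to the ideal $(R,\phi)$. Together with \eqref{eq:constant}, this gives (a).

For general $(z,y)$, the number $\Gamma(z,y,l)$ is the product of the values of $\delta\mathcal G(\cdot,l)$ at the points of $V$ above $(z,y)$. If it vanishes identically, then the holomorphic function $\mathcal G(\cdot,l)$ vanishes on an analytic subset of $V$ of full dimension. As $V$ is irreducible, it vanishes on $V$. Evaluating at $(1,\mathrm I)$ gives $\sum\xi_jl_j=0$.
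\end{proof}

\section{A zero estimate}\label{sec:zero}

Let $m,e\geq1$, and let $\tau_i\geq2$ and $d_i\geq1$ be integers, $1\leq i\leq m$. Put $\rho_i=\rho(\tau_i)$. We consider $m$ groups of variables $(z_i,Y_i,\X_i)$, where $z_i=\rho_iu_i$, $Y_i$ is a $\nu\times\nu$ matrix and, in this section, $\X_i$ is an $e$-tuple. We work on the open set where all $z_i$ are non-zero. For a polynomial or a holomorphic germ $P$, expand
\begin{equation}\label{eq:expand}
P\bigl((z_i+s_i,\ Y_i\Psi_{\tau_i}(z_i,s_i)+\eta_i,\ \X_i+\omega_i)_i\bigr)=\sum_\mm P_\mm\,\mm
\end{equation}
in monomials $\mm$ in the new variables $s_i,\eta_i,\omega_i$. Give $s_i$ the weight $1/(\tau_id_i)$, and give each entry of $\eta_i$ and $\omega_i$ the weight $1/d_i$. The \emph{index} $\ind_bP$ at a point $b$ is the least weight $\wt\mm$ for which $P_\mm(b)\neq0$.

\begin{prop}\label{prop:zero}
Let $D\geq1$ and $0<\varepsilon_0\leq1$. There exists $C$, depending only on $m,e,D,\varepsilon_0$ and $M$, with the following property. Assume that $\tau_i\geq C$ for all $i$, and that $d_i\geq C\tau_{i+1}d_{i+1}$ for $i<m$. Let $P$ be a polynomial over $\Q$, of degree at most $D\tau_id_i$ in $z_i$ and at most $Dd_i$ in $(Y_i,\X_i)$, which does not vanish identically on $(V\times\A^e)^m$. Suppose that $P$ has index at least $\varepsilon_0$ at a point $(1,\mathrm I,\alpha_i)_i$, where $\alpha_i\in\Q^e$. Put $\hh=h^*(P)+\sum\tau_id_i$. Then, for some $i$, one of the following holds.
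\begin{itemize}
\item[\rm(i)] $\tau_id_i\log\rho_i\leq C\hh$.
\item[\rm(ii)] $\alpha_i$ is a zero of a non-zero polynomial $Q$ over $\Q$ with $\deg Q\leq C$ and $h(Q)\leq C\hh/d_i$.
\end{itemize}
\end{prop}

\subsection{Straightening the flow}
Let $\mathcal D_i$ be the vector field $\dot z_i=1$, $\dot Y_i=-Y_iM(z_i)$. Near a point with $z$-coordinates $z_i^0$, put $\widetilde Y_i=Y_i\Psi(z_i^0,z_i-z_i^0)^{-1}$. We call $(z_i,\widetilde Y_i,\X_i)$ the \emph{straight coordinates} at this point. In these coordinates $\mathcal D_i=\partial/\partial z_i$, and the argument of $P$ in \eqref{eq:expand} is $(z_i+s_i,\widetilde Y_i+\widetilde\eta_i,\X_i+\omega_i)_i$, where
$$
\widetilde\eta_i=\bigl(\eta_i-Y_i(\Psi-\Psi_{\tau_i})(z_i,s_i)\bigr)\,\Psi(z_i^0,z_i+s_i-z_i^0)^{-1}\,.
$$
The difference $\Psi-\Psi_{\tau_i}$ is divisible by $s_i^{\tau_i}$, which has weight $1/d_i$. So this change of variables and its inverse preserve weighted orders. It follows that the index is the ordinary weighted order of vanishing in straight coordinates. It also follows that $P_\mm$ is a combination, with holomorphic coefficients, of partial derivatives of $P$ of weighted order at most $\wt\mm$ in these coordinates. Hence
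\begin{equation}\label{eq:inddrop}
\ind_bP_\mm\geq\ind_bP-\wt\mm\,.
\end{equation}

\subsection{A B\'ezout inequality}

\begin{lem}\label{lem:bezout}
Let $f=(f_1,\ldots,f_c)$ be polynomials in $\Q[t_1,\ldots,t_c]$ of degree at most $\delta_k$ in $t_k$, where the $\delta_k$ are positive integers. Put $\Pi=\prod_k\bigl((c+1)\delta_k\bigr)$. The multiplicities $\mu(b)$ of the isolated zeros $b$ of $f$ satisfy $\sum_b\mu(b)\leq\Pi$ and
$$
\mu(b)\,\delta_k\,h(b_k)\leq\Pi\,h(f),\qquad1\leq k\leq c\,.
$$
\end{lem}

\begin{proof}
For $\lambda\neq0$, consider the system $\lambda t_j^{(c+1)\delta_j}=f_j$, $1\leq j\leq c$. If $t_k$ has weight $1/\delta_k$, the left-hand sides are the leading terms. So the system has exactly $\Pi$ solutions, counted with multiplicity. As $\lambda\to0$ in $\C$, exactly $\mu(b)$ of them tend to $b$. This proves the first claim.

Fix $k$ and put $\chi(\lambda,T)=\lambda^a\prod(T-t_k)$, where the product runs over the solutions and $a$ is the least integer for which $\chi$ is a polynomial in $\lambda$. Then $\chi(0,T)$ is non-zero, and it is divisible by $(T-b_k)^{\mu(b)}$ by Hurwitz's theorem.

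Let $v$ be a place and let $|\lambda|_v=1$. If $t$ is a solution and $R=\max_j|t_j|_v^{\delta_j}>1$, then $R^{c+1}\leq\|f\|_vR^c$. Thus $R\leq\|f\|_v$ in all cases. The Mahler measure of $\chi(\lambda,\cdot)$, or its Gauss norm when $v$ is finite, is therefore at most $\|f\|_v^{\Pi/\delta_k}$. By the maximum principle, the same bound holds at $\lambda=0$. Summing over $v$ shows that the heights of the roots of $\chi(0,T)$ have sum at most $\Pi h(f)/\delta_k$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:zero}}
The implied constants depend only on $m,e,D,\varepsilon_0$ and $M$. List all the coordinates $t_1,t_2,\ldots$ in the order $u_1,Y_1,\X_1,u_2,Y_2,\ldots$. If $t_k=u_i$, put $\delta_k=\tau_id_i$ and $\partial_k=\mathcal D_i$. If $t_k$ is an entry of $Y_i$ or $\X_i$, put $\delta_k=d_i$ and $\partial_k=\partial/\partial t_k$. The sequence $(\delta_k)$ is non-increasing.

\subsubsection*{Choice of a subvariety}
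Let $\mathcal V=(V^\times\times\A^e)^m$, and let $Z_\theta$ be the set of points of $\mathcal V$ at which $P$ has index at least $\theta$. It is the zero set of the family $\mathcal F_\theta$ consisting of
\begin{itemize}
\item the $P_\mm$ with $\wt\mm<\theta$, multiplied by suitable powers of the $u_i$ and $\rho_i$;
\item the polynomials $R(z_i,Y_i)^{d_i}$, where $R$ runs over fixed equations of $V$.
\end{itemize}
By Lemma~\ref{lem:trunc}, these can be taken to be polynomials of degree $O(\delta_k)$ in $t_k$, with $h^*(\mathcal F_\theta)\ll\hh$. For $\theta\leq1$, the logarithm of their number is $O(\hh)$.

Put $\varepsilon_1=\varepsilon_0/(1+\dim\mathcal V)$. Choose nested irreducible components of $Z_{\varepsilon_1}\supset Z_{2\varepsilon_1}\supset\cdots\supset Z_{\varepsilon_0}$ through the given point. All have dimension less than $\dim\mathcal V$, so two consecutive ones coincide. We obtain $\theta$ and a component $Z\neq\mathcal V$ of $Z_\theta$, containing the given point, with $Z\subset Z_{\theta+\varepsilon_1}$.

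Every member of $\mathcal F_\theta$ has index at least $\varepsilon_1$ at every point of $Z$. For the $P_\mm$, this follows from \eqref{eq:inddrop}. For the other members, it follows from the invariance of $V^\times$, which gives $\ind R(z_i,Y_i)\geq1/d_i$ on $\mathcal V$.

\subsubsection*{Degrees and heights}
Let $c$ be the codimension of $Z$ in the ambient affine space. Call a set $I$ of indices a \emph{basis} if $t_I$ is a transcendence basis of $\Q(Z)$, and put $\deg_IZ=[\Q(Z):\Q(t_I)]$. Call a set $J$ of $c$ indices \emph{transversal} if the $\partial_j$, $j\in J$, span the normal space of $Z$ at its generic point.

Fix such sets $I$ and $J$. Let $\zeta$ be a tuple of roots of unity outside a suitable proper closed subset. Then $Z\cap\{t_I=\zeta\}$ consists of $\deg_IZ$ smooth points of $Z$ lying on no other component of $Z_\theta$. At each of them, $t_I$ is a system of local coordinates on $Z$ and the $\partial_j$, $j\in J$, span the normal space. As $\zeta$ varies, these points are Zariski dense in $Z$.

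Choose successively $c$ linear combinations $f_1,\ldots,f_c$ of the members of $\mathcal F_\theta$ such that these points are isolated zeros of $f$ on $\{t_I=\zeta\}$. Each choice only has to avoid finitely many proper linear subspaces, so the coefficients may be roots of unity. The restriction of $f$ to $\{t_I=\zeta\}$, written in the coordinates $t_k$, then has height $O(\hh)$.

Let $b$ be one of these points. Using addition in the straight coordinates at $b$, the map $Z\times\C^J\ni(b',w)\mapsto b'+w$ is a local isomorphism onto the ambient space. Since $f_j$ has index at least $\varepsilon_1$ at every $b'$, it belongs to the ideal generated by the monomials $w^a$ with $\sum_{k\in J}a_k/\delta_k\geq\varepsilon_1$. The $w_k$ are local coordinates on $\{t_I=\zeta\}$. Counting the remaining monomials gives
$$
\mu(b)\geq\frac{\varepsilon_1^c}{c!}\prod_{k\in J}\delta_k\,.
$$
Lemma~\ref{lem:bezout} now yields
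\begin{equation}\label{eq:degree}
\deg_IZ\cdot\prod_{k\in J}\delta_k\ll\prod_{k\notin I}\delta_k\,.
\end{equation}
When $J$ is the complement of $I$, it also yields
\begin{equation}\label{eq:height}
h(t_k(b))\ll\hh/\delta_k\quad\text{for all $k$, on a dense set of points $b\in Z$.}
\end{equation}

\subsubsection*{The variety $Z$ is a product}
Let $I_0$ be the set of indices $k$ such that, on $Z$, $t_k$ is transcendental over $\Q(t_1,\ldots,t_{k-1})$. It is a basis. Let $J_0$ be its complement. For each $j\in J_0$, there is a conormal form $\varpi_j=dt_j+\sum_{k<j}c_{jk}dt_k$ at the generic point of $Z$. Each $\partial_k$ is a non-zero multiple of $\partial/\partial t_k$ plus a combination of the $\partial/\partial t_l$ with $l>k$. Hence $\varpi_j(\partial_j)\neq0$, and $\varpi_j(\partial_k)=0$ for $k>j$. Thus $J_0$ is transversal and \eqref{eq:height} holds. Moreover, the generic tangent space of $Z$ has a basis of the form
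\begin{equation}\label{eq:tangent}
\partial_k-\sum_{j\in J_0,\ j>k}a_{kj}\partial_j,\qquad k\in I_0\,.
\end{equation}
If $a_{kj}\neq0$, then $(J_0\setminus\{j\})\cup\{k\}$ is transversal, and \eqref{eq:degree} gives $\delta_k\ll\delta_j$. When $C$ is large, this forces $t_k$ and $t_j$ to be entries of the same pair $(Y_i,\X_i)$. Each vector \eqref{eq:tangent} is therefore tangent to a single factor. Comparing dimensions, we get $Z=Z^{(1)}\times\cdots\times Z^{(m)}$, where $Z^{(i)}\subset V^\times\times\A^e$ is the closure of the $i$-th projection.

\subsubsection*{Conclusion}
Suppose that the index of some coordinate $u_i$ lies in $J_0$. Then $du_i$ kills all the vectors \eqref{eq:tangent}, so $u_i$ is constant on $Z$. Its value is $1/\rho_i$, which has height $\log\rho_i$. Now \eqref{eq:height} gives (i).

Otherwise, every $\mathcal D_i$ is one of the vectors \eqref{eq:tangent}, so every $Z^{(i)}$ is invariant under the flow. Choose $i$ with $Z^{(i)}\neq V^\times\times\A^e$. Let $Z'$ be a component through $\alpha_i$ of the fiber of $Z^{(i)}$ over $(1,\mathrm I)$. The graph of $\mathsf Y$ is dense in $V$, so $V^\times\times Z'\subset Z^{(i)}$. By the theorem on the dimension of fibers, equality holds. In particular, $Z'\neq\A^e$.

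Choose $1+\dim Z'$ coordinates of $\A^e$ containing a transcendence basis of $\Q(Z')$, and let $Q$ be the irreducible relation between them. If one of these coordinates occurs in $Q$, the others form a transcendence basis of $\Q(Z')$. Substituting them for the $\X_i$-coordinates in $I_0$ gives a basis $I$ with the same weights. Then \eqref{eq:degree}, with $J=J_0$, shows that the degree of $Q$ in that coordinate is $O(1)$. Thus $\deg Q\ll1$.

Up to a scalar, $Q$ is the only polynomial of degree at most $\deg Q$ in these coordinates that vanishes at the projections of the points in \eqref{eq:height}. By Cramer's rule, it can be normalized so that $h(Q)\ll\hh/d_i$. This is (ii).\qed

\section{Proof of Theorem~\ref{thm:linear}}\label{sec:proof}

We may assume that $\varepsilon<1$ and that $\K$ contains the coefficients of $M$ and $\Gamma$. Suppose that the theorem is false. For every $n\geq1$, there are then $x_n\in A(\K)$ and a tuple $\ell_n$, with associated form $G_n$, such that
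\begin{equation}\label{eq:bad}
0<|G_n(x_n)|<n^{-1}H(\ell_n)^{-n}H(x_n)^{-\varepsilon}\,.
\end{equation}
Here a coordinate of $x_n$ of largest modulus is normalized to be $1$. Clear denominators, expand in an integral basis of $\K$, and apply Theorem~\ref{thm:B} to the products of the $\xi_j$ with this basis. We get $-\log|G_n(x_n)|\ll1+h(\ell_n)+h(x_n)$. Comparison with \eqref{eq:bad} shows that
$$
h(x_n)\to\infty\qquad\text{and}\qquad h(\ell_n)=o(h(x_n))\,.
$$
For large $n$, write $x_n=2^{k_n}\mathbf v_n$ in $A(\K)\otimes\mathbb R$, with $k_n\in\mathbb N$ and $1\leq|\mathbf v_n|<2$. Put $h_n=4^{k_n}$.

\subsection{Strategy of proof}
We first place the points $x_n$ on subvarieties of bounded degree and negligible height, of the least possible dimension. We then select several points with widely separated heights and nearly equal vectors $\mathbf v_n$. Siegel's lemma gives a section of a Vojta line bundle whose coefficients are polynomials in $(z_i,y_i)$ and which is very small at these points. By Lemma~\ref{lem:trunc}, its rescaled height is negligible. The product formula forces it to have a large index. Proposition~\ref{prop:zero} then contradicts the minimality of the dimension.

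\subsection{Subvarieties of negligible height}
Fix a non-principal ultrafilter on $\mathbb N$. Limits in $n$ and the words ``almost all $n$'' now refer to it. We may assume that the normalized coordinate is $X_0$ for almost all $n$, and we use the affine coordinates $\X=(X_1,\ldots,X_N)$.

In the ultrapower of $\Q$, the sequences $(a_n)$ with $h(a_n)/h_n\to0$ form a subfield $\mathbb F\supset\Q$. Let $x=(x_n)$, and let $e$ be the transcendence degree of $\mathbb F(x)$ over $\mathbb F$. By Noether normalization, after a linear change of $\X$ over $\mathbb Q$, the coordinates $\X^\flat=(X_1,\ldots,X_e)$ of $x$ are algebraically independent over $\mathbb F$ and the others are integral over $\mathbb F[x^\flat]$. The points $x_n$ remain bounded in $\C^N$.

For $j>e$, let $\phi_j\in\mathbb F[\X^\flat][X_j]$ be the monic minimal polynomial of the $j$-th coordinate. Represent it by monic polynomials $\phi_{j,n}$ over $\Q$ of bounded degree. Put
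$$
\beta_n=1+h(\ell_n)+h\bigl((\phi_{j,n})_j\bigr),\qquad\text{so that}\quad\beta_n/h_n\to0\,.
$$
For almost all $n$, we have $\phi_{j,n}(x_n)=0$ and $(\partial\phi_{j,n}/\partial X_j)(x_n)\neq0$. In particular $e\geq1$, since otherwise $h(x_n)\ll\beta_n$. Let $Z_n$ be the unique component through $x_n$ of the zero set of the $\phi_{j,n}$. The following properties hold.
\begin{itemize}
\item[(Z1)] For almost all $n$, $Z_n$ has dimension $e$ and bounded degree, is finite over $\A^e$, and is contained in $A$.
\item[(Z2)] For almost all $n$, the points of height $O(\beta_n)$ are dense in $Z_n$.
\item[(Z3)] For every $C$, there exists $c>0$ such that, for almost all $n$, no non-zero polynomial over $\Q$ of degree at most $C$ and height at most $ch_n$ vanishes at $x_n^\flat$.
\end{itemize}
In (Z1), only the inclusion in $A$ needs an argument. The unique component through $x$ of the zero set of the $\phi_j$ is the closure of $x$ over $\mathbb F$, and this closure lies in $A$. So there is $R\in\mathbb F[\X]$, with $R(x)\neq0$, whose product with each equation of $A$ has a power in the ideal $(\phi_j)_j$. These finitely many identities hold for almost all $n$. For (Z2), take the points at which $\X^\flat$ consists of roots of unity. Finally, a failure of (Z3) would give a non-trivial relation over $\mathbb F$ between the coordinates of $x^\flat$.

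\subsection{Choice of the parameters}
Put $m=e+1$ and fix an integer $\kappa\geq18m[\K:\mathbb Q]/\varepsilon$. Let $\sigma$ be the inverse of a large integer, to be fixed in Lemma~\ref{lem:aux}. We then choose $m$ indices $n_1,\ldots,n_m$ in turn, and finally a large integer $d$ divisible by $1/\sigma$. \emph{Neither $\sigma$ nor the implied constants depend on the $n_i$ or on $d$.} From now on, we write the subscript $i$ for $n_i$. Set
$$
\tau_i=\lceil h_i/\log h_i\rceil,\quad\rho_i=\rho(\tau_i),\quad\Omega=dh_m,\quad d_i=\Omega/h_i,\quad\mu_i=\kappa\sigma d_i\,,
$$
$$
\Theta=\sum_{i=1}^md_i(\tau_i+\beta_i)\,.
$$
The ratios $\Theta/\Omega$ and $d_i/(\tau_{i+1}d_{i+1})$ do not depend on $d$, and the second is at least $(\log h_{i+1})/(2h_i)$. Since $(\mathbf v_n)$ has a limit, we can choose the $n_i$, inside any prescribed member of the ultrafilter, so that
\begin{itemize}
\item $|\mathbf v_i-\mathbf v_{i+1}|^2\leq\sigma$ for $i<m$;
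\item $\Theta/\Omega$ is as small as we wish;
\item the $\tau_i$ and the $d_i/(\tau_{i+1}d_{i+1})$ are as large as we wish.
\end{itemize}
The $d_i/d$ are then powers of $4$. As $\tau_i\log\rho_i\sim h_i$, we may also assume that
\begin{equation}\label{eq:rho}
\Omega/2\leq\tau_id_i\log(\rho_i/2)\leq\tau_id_i\log\rho_i\leq2\Omega\,.
\end{equation}

Write $\Gamma=\sum_k\Gamma^{[k]}(y,L)z^k$. Let $o_i$ be the least $k$ such that $\Gamma^{[k]}(y,\ell_i(1,\X))$ does not vanish identically on $\A^t\times Z_i$. It exists by Lemma~\ref{lem:Gamma}(b), because $G_i(x_i)\neq0$. It is $O(1)$, because the non-zero elements of the finite-dimensional space spanned by the $\Gamma(z,y,l)$, $l\in\C^r$, have bounded order at $z=0$. Put
$$
\Gamma_i=\sum_{k<\tau_i}\Gamma^{[k+o_i]}\bigl(y_i,\ell_i(1,\X_i)\bigr)z_i^k\,,
$$
where $y_i$ and $\X_i$ are copies of the tuples $y$ and $\X$. The degree of $\Gamma_i$ in $(y_i,\X_i)$ is at most a constant $c_1$. By Lemma~\ref{lem:trunc}, $h^*(\Gamma_i)\ll\tau_i+\beta_i$.

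\subsection{The auxiliary polynomial}
For $p_i\in A$, write $p_i'=2^{k_m-k_i}p_i$. Embed the product of the closures $\overline Z_i\subset A$ in $(\PP^N)^{2m-1}$ by means of the points $p_i$ and the differences $p_i'-p_{i+1}'$. Consider the monomials of degree $\sigma d_i$ in the coordinates of $p_i$ and of degree $d$ in the coordinates $\mathbf W_i$ of each difference. Choose a maximal set $\mathcal M$ of such monomials whose restrictions are linearly independent.

These monomials are sections of a line bundle whose class is a sum of nef classes. We bound its top self-intersection from below by a single term: the product of the $e$-th powers of the classes coming from $p_m$ and from the $m-1$ differences. When $p_{i+1}$ is fixed, the class coming from the $i$-th difference is numerically $d_i\cL$ on $\overline Z_i$. So this term equals $\sigma^e\prod_id_i^e\deg Z_i$. By the Hilbert polynomial of the associated Segre--Veronese embedding, we have, for large $d$,
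\begin{equation}\label{eq:dimM}
|\mathcal M|\geq\frac{\sigma^e}{2\,(me)!}\prod_id_i^e\,.
\end{equation}
We dehomogenize by writing $p_i=(1,\X_i)$. Let $\mathcal P$ be the $\Q$-span of the products of an element of $\mathcal M$ and a monomial which, for every $i$, has degree less than $\sigma\tau_id_i$ in $u_i$ and less than $d_i$ in each entry of $y_i$.

Using the notation of Section~\ref{sec:ab}, put
$$
\mathbf B_i=\mathbf B\bigl(\boldsymbol\Delta^{\circ(k_m-k_i)}(1,\X_i),\ \boldsymbol\Delta^{\circ(k_m-k_{i+1})}(1,\X_{i+1})\bigr),\qquad i<m\,.
$$
Its entries have degree at most $2d_i/d$ in $\X_i$ and at most $2d_{i+1}/d$ in $\X_{i+1}$. By submultiplicativity, $h(\mathbf B_i)\ll d_i/d$.

For $P\in\mathcal P$ and $b\in\{0,\ldots,N\}^{m-1}$, let $P_b$ be obtained by replacing each $\mathbf W_i$ with the column $b_i$ of $\mathbf B_i$. Its degree in $\X_i$ is at most $d_i'$, where $d_i'=(2+\sigma)d_i$ if $i\in\{1,m\}$ and $d_i'=(4+\sigma)d_i$ otherwise. We also have $h^*((P_b)_b)\leq h^*(P)+O(\Theta)$.

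\begin{lem}\label{lem:aux}
If $\sigma$ is small enough and $d$ is large, there exist a non-zero $P\in\mathcal P$ and polynomials $R_{i,b},S_{i,b}$, of degree $O(d_j)$ in $(y_j,\X_j)$ for each $j$, such that
\begin{equation}\label{eq:ideal}
P_b=\sum_{i=1}^m\bigl(\Gamma_i^{\mu_i}R_{i,b}+u_i^{\tau_i\mu_i}S_{i,b}\bigr)\quad\text{on }\prod_i(\A^{1+t}\times Z_i)
\end{equation}
for every $b$. Moreover, the family formed by $P$ and all the $R_{i,b},S_{i,b}$ satisfies $h^*\ll\Theta$.
\end{lem}

\begin{proof}
Let $\Q[y]_{<a}$ denote the polynomials of degree less than $a$ in each variable. Let $\Q[Z_i]_{\leq a}$ be the image in $\Q[Z_i]$ of the polynomials of degree at most $a$, and let $\varphi_i(a)$ be its dimension. Assume that $c_1\kappa\sigma<1$ and put
\begin{align*}
\mathcal R_i&=\Q[u_i]/(u_i^{\tau_i\mu_i})\otimes\Q[y_i]_{<d_i}\otimes\Q[Z_i]_{\leq5d_i}\,,\\
\mathcal R_i'&=\Q[u_i]/(u_i^{\tau_i\mu_i})\otimes\Q[y_i]_{<d_i-c_1\mu_i}\otimes\Q[Z_i]_{\leq5d_i-c_1\mu_i}\,.
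\end{align*}
By the choice of $o_i$, the reduction of $\Gamma_i$ modulo $u_i$ is a non-zero element of the domain $\Q[y_i]\otimes\Q[Z_i]$. Thus multiplication by $\Gamma_i^{\mu_i}$ maps $\mathcal R_i'$ injectively into $\mathcal R_i$. For large $d$, its cokernel $\mathcal Q_i$ has dimension
$$
\tau_i\mu_i\bigl(d_i^t\varphi_i(5d_i)-(d_i-c_1\mu_i)^t\varphi_i(5d_i-c_1\mu_i)\bigr)\leq c_2\kappa^2\sigma^2\tau_id_i^{1+t+e}\,.
$$
Here $c_2$ is independent of $\sigma$, since $\varphi_i(a)\sim(\deg Z_i)a^e/e!$ and $\deg Z_i$ is bounded.

Require every $P_b$ to have image zero in $\mathcal Q_1\otimes\cdots\otimes\mathcal Q_m$. We have $\dim\mathcal P=|\mathcal M|\prod_i\sigma\tau_id_i^{1+t}$. By \eqref{eq:dimM}, the number of linear conditions, divided by $\dim\mathcal P$, is at most
$$
2\,(me)!\,(N+1)^{m-1}(c_2\kappa^2)^m\sigma^{m-e}\,.
$$
As $m-e=1$, we can fix $\sigma$ so that this is at most $1/2$.

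The kernel of $\bigotimes\mathcal R_i\to\bigotimes\mathcal Q_i$ is the sum over $i$ of the subspaces obtained by replacing $\mathcal R_i$ with $\Gamma_i^{\mu_i}\mathcal R_i'$. So every $P$ satisfying our conditions satisfies \eqref{eq:ideal}, with $R_{i,b}$ and $S_{i,b}$ in
$$
\bigotimes_j\bigl(\Q[u_j]_{<2\tau_j\mu_j}\otimes\Q[y_j]_{<d_j}\otimes\Q[Z_j]_{\leq5d_j}\bigr)\,.
$$
Choose a monomial basis of this space, and regard \eqref{eq:ideal} as a linear system in the coefficients of $P$, $R_{i,b}$ and $S_{i,b}$. It has $O(\dim\mathcal P)$ unknowns. The projection of its solution space to $\mathcal P$ has dimension at least $\frac12\dim\mathcal P$.

By (Z2), this system is equivalent to its evaluations at the points where $u_i$ and the entries of $y_i$ are roots of unity and $\X_i\in Z_i$ has height $O(\beta_i)$. By the bounds for $h(\mathbf B_i)$ and $h^*(\Gamma_i)$, each such evaluation is a linear equation of height $O(\Theta)$. The solution space is defined over a number field $\mathbb L\supset\K(\rho_1,\ldots,\rho_m)$ which contains the coefficients of the $\phi_{j,i}$ and does not depend on $d$.

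For large $d$, Siegel's lemma therefore gives a basis of solutions whose heights have sum $O(\Theta\dim\mathcal P)$. At least $\frac12\dim\mathcal P$ of these solutions have $P\neq0$, so one of them has height $O(\Theta)$. It remains to normalize one of its coordinates to be $1$.
\end{proof}

\subsection{Lower bound for the index}
Let $\mathsf X_i(\omega_i)$ be the power series parametrization of $Z_i$ at $x_i$ with $\mathsf X_i^\flat=x_i^\flat+\omega_i$. Put
$$
\widehat P_b=P_b\bigl((z_i,y_i,\X_i)=(1+s_i,\ \mathsf y_{\tau_i}(s_i)+\eta_i,\ \mathsf X_i(\omega_i))\bigr)\in\mathbb L[[s,\eta,\omega]]\,,
$$
with the weights of Section~\ref{sec:zero}. Fix $b^0$ such that, for each $i<m$, the column $b_i^0$ of $\mathbf B_i(x_i,x_{i+1})$ is non-zero. These columns represent the differences on a dense open subset of $\prod Z_i$. Hence $P_{b^0}$ does not vanish identically on $\prod(\A^{1+t}\times Z_i)$, and $\widehat P_{b^0}\neq0$.

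\begin{lem}\label{lem:index}
If $\Theta/\Omega$ is small enough, the least weight $w$ of a monomial occurring in $\widehat P_{b^0}$ satisfies $w\gg1$.
\end{lem}

\begin{proof}
Fix a monomial $\mm$ of weight $w$ occurring in $\widehat P_{b^0}$, and let $\gamma_b$ be its coefficient in $\widehat P_b$. Since $\mathbf B_i$ has rank one on $A^2$, its columns are multiples of the column $b_i^0$ by power series. The constant terms of these series form a coordinate vector $(a_{i,j})_j$ of $x_i'+x_{i+1}'$. By the minimality of $w$, we get $\gamma_b=\gamma_{b^0}\prod_ia_{i,b_i}^d$. The product formula gives
\begin{equation}\label{eq:product}
\sum_vn_v\log\max_b|\gamma_b|_v=d\sum_{i<m}h(x_i'+x_{i+1}')\,.
\end{equation}
We bound the left-hand side by Cauchy's inequality on suitable polydiscs.

\subsubsection*{The radii}
For $j>e$, the series $T=\mathsf X_{i,j}-x_{i,j}$ satisfies an equation $T=\psi_j(\omega_i,T)$, obtained by expanding $\phi_{j,i}$ at $x_i$ and dividing by $(\partial\phi_{j,i}/\partial X_j)(x_i)$. Every monomial of $\psi_j$ is divisible by $T^2$ or by an entry of $\omega_i$, and $h((\psi_j)_j)\ll h_i$. Put $K_v=\|(\psi_j)_j\|_v$ if $v$ is finite, and $K_v=2\|(\psi_j)_j\|_v$ otherwise. Iterating the equation shows that $T$ converges for $|\omega_i|_v<K_v^{-2}$, with $|T|_v\leq K_v^{-1}\leq1$.

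Let $\Sigma$ be the set of places of $\mathbb L$ above the given embedding $\K\subset\C$. Then $\sum_{v\in\Sigma}n_v\geq1/[\K:\mathbb Q]$. We take the following radii.
\begin{itemize}
\item For $s_i$: the radius $|q\rho_i|_v$ if $v$ is finite, and $1/\rho_i$ otherwise.
\item For $\eta_i$ and $\omega_i$: the radii $1$ and $K_v^{-2}$, both multiplied by $\exp(-h_i)$ if $v\in\Sigma$.
\end{itemize}
The sum $\sum_vn_v\log(1/\text{radius})$ is $O(h_i/\tau_i)$ for $s_i$, and $O(h_i)$ for $\eta_i$ and $\omega_i$. So the radii contribute $O(w\Omega)$ in total to Cauchy's bound for the coefficient of $\mm$.

\subsubsection*{A bound at every place}
Let $v$ be finite. For $k<\tau_i$, both $q^kk!M_k(1)$ and $\rho_i^k/k!$ are integral. On our polydisc, we thus have $|y_i|_v\leq1$, $|u_i|_v\leq|\rho_i|_v^{-1}$ and $|\mathsf X_i|_v\leq\|x_i\|_v$, where $\|x_i\|_v=\max(1,\max_j|x_{i,j}|_v)$.

Let $v$ be archimedean. The series $\Psi(1,s)$ converges at $v$ for $|s|_v<1$. As $\rho_i$ is large, we have $|y_i|_v\leq3$, $|u_i|_v\leq2/\rho_i\leq1$ and $|\mathsf X_i|_v\leq2\|x_i\|_v$.

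In both cases,
\begin{equation}\label{eq:trivial}
\log|\widehat P_b|_v\leq\log\|(P_b)_b\|_v^*+\sum_i\bigl(d_i'\log\|x_i\|_v+\sigma\tau_id_i\log^+|\rho_i|_v^{-1}+O(d_i)\bigr),
\end{equation}
and the terms $O(d_i)$ are absent when $v$ is finite.

\subsubsection*{A bound at the places of $\Sigma$}
Let $v\in\Sigma$. By Schwarz's lemma, $|\mathsf X_i-x_i|_v\leq\exp(-h_i)$ on our polydisc. The errors made in truncating $\Psi$ and the coefficients of $\Gamma$ are at most $(O(1)/\tau_i)^{\tau_i}=\exp(-h_i+o(h_i))$. The coefficients of $\ell_i$ have modulus at most $\exp(O(\beta_i))$. The terms $\Gamma^{[k]}(y,\ell_i(x_i))$ with $k<o_i$ vanish. Therefore
$$
\Gamma_i=z_i^{-o_i}\,\Gamma\bigl(z_i,\mathsf y(z_i),\ell_i(x_i)\bigr)+O\bigl(\exp(-h_i+o(h_i))\bigr)
$$
on the polydisc. Lemma~\ref{lem:Gamma}(a) and \eqref{eq:bad} now give $|\Gamma_i|_v\leq\exp(-\varepsilon h_i/2)$. By \eqref{eq:rho}, both $|\Gamma_i|_v^{\mu_i}$ and $|u_i|_v^{\tau_i\mu_i}$ are at most $\exp(-\kappa\sigma\varepsilon\Omega/2)$. It follows from \eqref{eq:ideal} that
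\begin{equation}\label{eq:small}
\log|\widehat P_b|_v\leq\log\|(R_{i,b},S_{i,b})_{i,b}\|_v^*-\kappa\sigma\varepsilon\Omega/2+O(\Theta)\,.
\end{equation}

\subsubsection*{Comparison}
We insert \eqref{eq:small} for $v\in\Sigma$ and \eqref{eq:trivial} for $v\notin\Sigma$ in \eqref{eq:product}. Using \eqref{eq:rho} and the choice of $\kappa$, we find
$$
d\sum_{i<m}\hat h(x_i'+x_{i+1}')\leq\sum_id_i'\,\hat h(x_i)+2m\sigma\Omega-9m\sigma\Omega+O(\Theta+w\Omega)\,.
$$
On the other hand, the parallelogram law gives
$$
\sum_id_i'\,\hat h(x_i)-d\sum_{i<m}\hat h(x_i'+x_{i+1}')=\sigma\Omega\sum_i|\mathbf v_i|^2+\Omega\sum_{i<m}|\mathbf v_i-\mathbf v_{i+1}|^2\leq5m\sigma\Omega\,.
$$
Hence $2m\sigma\ll\Theta/\Omega+w$, and the lemma follows.
\end{proof}

\subsection{End of the proof of Theorem~\ref{thm:linear}}
The coordinate ring $\mathcal O$ of $\prod(\A^{1+t}\times Z_i)$ is a domain. It is finite, of bounded degree, over the polynomial ring in the $(u_i,y_i,\X_i^\flat)$. Let $P^\flat$ be the norm of $P_{b^0}$. This is a non-zero polynomial in these variables, divisible by $P_{b^0}$ in $\mathcal O$. Its value at a general point is the product of the values of $P_{b^0}$ above that point.

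The monic equations $\phi_{j,i}$ show that $\X_i$ grows at most like a bounded power of $\X_i^\flat$ on $Z_i$. They also show that $|\X_i|_v\leq\|(\phi_{j,i})_j\|_v$ whenever $|\X_i^\flat|_v\leq1$. Consequently, $P^\flat$ has degree $O(\tau_id_i)$ in $z_i$ and $O(d_i)$ in $(y_i,\X_i^\flat)$. Cauchy's inequality on unit polydiscs gives $h^*(P^\flat)\ll\Theta$.

Regard $P^\flat$ as a polynomial in the $(z_i,Y_i,\X_i^\flat)$. It does not vanish identically on $(V\times\A^e)^m$, because $(z,y)$ is algebraically independent on $V$. By Lemma~\ref{lem:index} and the divisibility by $P_{b^0}$, its index at $(1,\mathrm I,x_i^\flat)_i$ is at least a constant $\varepsilon_0>0$.

The constant $C$ of Proposition~\ref{prop:zero} is therefore independent of the $n_i$ and of $d$. We may thus choose the $n_i$ so that the conditions on $\tau_i$ and $d_i$ in that proposition hold, and so that (Z3) applies to them with this $C$. By \eqref{eq:rho}, alternative (i) gives $\Omega\ll\Theta$. Alternative (ii) gives a non-zero polynomial of degree at most $C$ and height $O(h_i\Theta/\Omega)$ vanishing at $x_i^\flat$. When $\Theta/\Omega$ is small enough, the first is absurd and the second contradicts (Z3).\qed

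\section{Proofs of Theorem~\ref{thm:main} and Corollary~\ref{coro:elliptic}}\label{sec:deduce}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first extend Theorem~\ref{thm:linear} to numbers $\xi_j\in\Eb$. Let $\mathbb E$ be the fraction field of $\E$. Let $\mathcal N(L)$ be the norm of $\sum\xi_jL_j$ from $\mathbb E(\xi_1,\ldots,\xi_r)$ to $\mathbb E$, multiplied by a non-zero constant so that its coefficients lie in $\E$. Let $k$ be its degree. Since $\K\subset\mathbb E$, a vector $l\in\K^r$ is a zero of $\mathcal N$ if and only if $\sum\xi_jl_j=0$. Moreover,
$$
|\mathcal N(l)|\ll\Bigl|\sum\xi_jl_j\Bigr|\,\|l\|^{k-1}\,.
$$
The form $\mathcal N(\ell(X))$ is a combination, with fixed coefficients in $\E$, of sections of $\cL^k$ over $\K$ of height $O(H(\ell)^k)$. Apply Theorem~\ref{thm:linear} to the embedding defined by $\cL^k$, with $\varepsilon/k$ in place of $\varepsilon$. As $\|\ell(x)\|\ll H(\ell)^{[\K:\mathbb Q]}\|x\|$, the desired extension follows.

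Now let the embedding be arbitrary, and let $\cL=\mathcal O(1)|_A$. We may fix $D'=\deg_XP\leq D$. Write $P(\xi,X)=\sum_a\xi^aP_a(X)$, where $\xi^a$ runs over the monomials of degree at most $D$. For large $k\geq D$, the bundle $\cL'=(\cL\otimes[-1]^*\cL)^k$ defines a symmetric and projectively normal embedding, and $\cL'\otimes\cL^{-D'}$ is generated by finitely many sections over $\K$.

Fix continuous metrics on these bundles. Since $A(\C)$ is compact, at each point $x$ one of these sections, say $S$, has norm bounded below by a positive constant. The products $SP_a$ are linear forms in the new embedding, of height $O(H(P))$. The new height of $x$ is $O(H(x)^c)$ for a fixed $c>0$. The extension just proved, applied to $\sum_a\xi^aSP_a$ with $\varepsilon/c$, gives the result.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:elliptic}]
Apply Theorem~\ref{thm:main}, with $\varepsilon/2$, to the embedding $(1:x:y)$ and the form $X_1-\xi X_0$. Since $H(1:x:y)\ll H(x)^{3/2}$, we obtain $|x(P)-\xi|\gg H(x(P))^{-3\varepsilon/4}$ whenever $x(P)\neq\xi$. Northcott's theorem completes the proof.
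\end{proof}

\section{State of the art}\label{sec:history}

We close by situating our results and methods among earlier ones.

\subsection{The case of algebraic targets}
Siegel \cite{Si} obtained the one-dimensional case of Theorem~\ref{thm:A} by combining descent with the Thue--Siegel theorem. Faltings \cite{Fa} proved the general case by developing Vojta's proof of the Mordell conjecture \cite{Vo1}. Vojta \cite{Vo2} and R\'emond \cite{Re} treated semiabelian varieties.

The line bundle of Section~\ref{sec:proof}, the use of norms and the descent on the dimension come from these works. Our treatment of the height of this bundle is close to Bombieri's \cite{Bo}. That targets of negligible height can be allowed to move goes back to Vojta \cite{Vo3}.

Proposition~\ref{prop:zero} is modeled on Faltings' product theorem, in the explicit form given by Evertse \cite{Ev}, and on Philippon's multiplicity estimates \cite{Ph}. The perturbation used in Lemma~\ref{lem:bezout} is Canny's \cite{Ca}. Jets with separated weights along a truncated solution of a differential equation, namely the logarithm, also occur in the recent proof that $\pi$ has irrationality exponent $2$ \cite{OA}. The interpolation theorem used there is geometric, whereas our zero estimate rests on the rescaled height $h^*$. The $p$-adic size of the rescaling factor $\rho(\tau)$, for $p\leq\tau$, is that of Dwork's constant.

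\subsection{The case of $E$-functions}
Lower bounds for polynomials in values of $E$-functions originate in the same memoir of Siegel, and were developed by Lang and Shidlovskii (see \cite{Sh}). Bounds valid without any independence assumption, in the form of an alternative as in Theorem~\ref{thm:B}, are due to Fischler and Rivoal \cite{FR1} and to Adamczewski and Faverjon \cite{AF1,AF2}. We use them to obtain uniformity in $\ell$. The count of conditions by a difference of Hilbert functions, as in Lemma~\ref{lem:aux}, also appears in \cite[Lem.\ 3.1]{AF1}.

Building on work of Chudnovsky \cite{Ch}, Fischler and Rivoal \cite{FR2} proved that the irrational values at rational points of $E$-functions with rational coefficients have irrationality exponent $2$. For these numbers and $\K=\mathbb Q$, this gives Corollary~\ref{coro:elliptic} with $2+\varepsilon$ in place of $\varepsilon$. Measures for $e^\alpha$, with $\alpha$ any non-zero algebraic number, can be found in \cite{FR3}.

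Inserting such measures in Siegel's descent does not give Corollary~\ref{coro:elliptic}. Division by $n$ on an elliptic curve divides logarithmic heights by $n^2$, but it leads to polynomials of degree $n^2$ in the target. By Dirichlet's principle, the exponent in any transcendence measure grows at least linearly with the degree, which cancels the gain. Our proof avoids this loss by working with the $E$-functions themselves.

\end{document}
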